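\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\1}{\mathbf{1}}

\begin{document}

\title{Asymptotics of graphical partitions and of chains in the dominance order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the asymptotic number of partitions of an even integer $n$ that are degree sequences of simple graphs. They form a fraction $(c+o(1))n^{-\theta_2/2}$ of all partitions of $n$, where $\theta_2$ is the persistence exponent of the stationary Gaussian process with correlation $(1+|u|/2)e^{-|u|/2}$, and $0.072<\theta_2/2<0.094$. We also show that $k$ independent uniform partitions of $n$ form a chain in the dominance order with probability $(c_k+o(1))n^{-\theta_k}$, where $\theta_k$ is the non-collision exponent of $k$ independent copies of that process. This gives the exact rates in two problems of Wilf and Macdonald.
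\end{abstract}

\tableofcontents

\section{Introduction}

This paper treats two counting problems for integer partitions as problems about paths that do not cross. A partition is \emph{graphical} if its parts are the vertex degrees of a simple graph. Our main result is an asymptotic formula for the number of graphical partitions of an even integer $n$. Their share of all partitions of $n$ is asymptotic to a constant times a power of $n$, and the power is determined by an explicit Gaussian process. The same argument gives the asymptotic probability that several independent random partitions form a chain in the dominance order. The proof joins the study of random partitions to the theory of random walks in cones.

Let $p(n)$ be the number of partitions of $n$ and let $g(n)$ be the number of graphical ones. Degree sums are even, so we consider $g(n)$ only for even $n$. We write a partition as $\lambda=(\lambda_1\ge\lambda_2\ge\cdots)$, padded with zeros, and its conjugate as $\lambda'$. For partitions $\lambda,\tilde\lambda$ of $n$, we say that $\lambda$ \emph{dominates} $\tilde\lambda$, and write $\lambda\succeq\tilde\lambda$, if $\lambda_1+\dots+\lambda_j\ge\tilde\lambda_1+\dots+\tilde\lambda_j$ for every $j$.

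Wilf conjectured in 1982 that $g(n)/p(n)\to0$. Macdonald had conjectured earlier that two independent uniform partitions of $n$ are comparable with probability tending to $0$; see \cite{Pittel99} for both questions. Erd\H{o}s and Richmond \cite{ER} proved that $g(n)/p(n)$ is at least of order $n^{-1/2}$, and Rousseau and Ali \cite{RA} showed that its upper limit is at most $1/4$. Pittel \cite{Pittel99} proved both conjectures, and later obtained bounds of the form $\exp(-c\log n/\log\log n)$ \cite{Pittel18}. Melczer, Michelen and Mukherjee \cite{MMM} gave the first polynomial upper bounds in both problems, in particular $g(n)/p(n)=O(n^{-0.003})$. The bounds of \cite{ER} and \cite{MMM} are the best known to us. They do not show that a decay exponent exists.

Random walks in cones, whose general theory is due to Denisov and Wachtel \cite{DW}, have been used to study many constrained combinatorial objects. Our Weyl chamber viewpoint follows, and our method resembles, the work of Hoffman, Rizzolo and Slivken \cite{HRS} on permutations with no long decreasing subsequence. They encode a permutation by two words, whose letter counts form a walk that stays close to a Weyl chamber. Their comparison is poor near the ends of the walk, but its errors are summable over geometrically growing scales, as they show by following a harmonic function from each scale to the next. We also encode by words and compare one scale at a time. Here the path confined to the chamber is the integral of the letter counts, and the letters are not identically distributed. No explicit harmonic function is available, so we use a principal eigenfunction in its place. The description of persistence exponents as eigenvalues is familiar; see \cite{AMZ}. Balister, Donderwinkel, Groenland, Johnston and Scott \cite{BDGJS} used an integrated random walk to count degree sequences with a given number of vertices, and our walk is an inhomogeneous relative of theirs.

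\section{Main Results}

\subsection{From partitions to pairs of sets}

Let $r=\max\{i:\lambda_i\ge i\}$ be the side of the Durfee square of $\lambda$. For $1\le i\le r$ put
\[
a_i=\lambda_i-i+1,\qquad b_i=\lambda_i'-i .
\]
These are the Frobenius coordinates of $\lambda$, with each diagonal cell counted in its row. Set
\[
A(\lambda)=\{a_1,\dots,a_r\},\qquad B(\lambda)=\{b_1,\dots,b_r\}\setminus\{0\}.
\]
The map $\lambda\mapsto(A(\lambda),B(\lambda))$ is a bijection from the partitions of $n$ to the pairs of finite sets of positive integers with
\begin{equation}\label{pair}
\#A-\#B\in\{0,1\},\qquad \sum_{a\in A}a+\sum_{b\in B}b=n .
\end{equation}
To a finite set $A$ we attach two functions of $x\ge0$,
\[
D_A(x)=\#\{a\in A:a>x\},\qquad F_A(x)=\int_x^\infty D_A=\sum_{a\in A}(a-x)_+ .
\]
We will see in Lemma \ref{order} that both graphicality and dominance say that certain of the functions $F_A$ do not cross.

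\subsection{A stationary Gaussian process}

For a standard Brownian motion $\beta$, define
\[
\zeta(u)=e^{-u/2}\int_0^{e^u}\frac{\beta(t)}{t}\,dt=e^{-u/2}\int_0^{e^u}(u-\log t)\,d\beta(t),\qquad u\in\R .
\]
This is a centered stationary Gaussian process with covariance $(2+|u|)e^{-|u|/2}$. For $k\ge2$ and independent copies $\zeta^1,\dots,\zeta^k$, let
\begin{equation}\label{theta}
\theta_k=-\lim_{t\to\infty}\frac1t\log\P\big(\zeta^1\ge\zeta^2\ge\dots\ge\zeta^k\text{ on }[0,t]\big).
\end{equation}
In Section \ref{gauss} we show that the limit exists and is finite, and that $e^{-\theta_k}$ is the leading eigenvalue of a compact operator. Since $\zeta^1-\zeta^2$ has the law of $\sqrt2\,\zeta$, the number $\theta_2$ is the persistence exponent of $\zeta$.

\begin{theorem}\label{wilf}
There is a constant $c_*\in(0,\infty)$ such that, as $n\to\infty$ through even integers,
\[
g(n)\sim c_*\,n^{-\theta_2/2}\,p(n).
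\]
\end{theorem}

\begin{theorem}\label{macdonald}
For every $k\ge2$ there is a constant $c_k\in(0,\infty)$ such that independent uniform partitions $\lambda^1,\dots,\lambda^k$ of $n$ satisfy
\[
\P(\lambda^1\succeq\lambda^2\succeq\dots\succeq\lambda^k)\sim c_k\,n^{-\theta_k}\qquad(n\to\infty).
\]
\end{theorem}

Both theorems are proved in Section \ref{main}. We do not know closed forms for the exponents or the constants. The Appendix proves the following bounds.

\begin{proposition}\label{bounds}
We have $\dfrac1{4\sqrt3}\le\theta_2\le\dfrac3{16}$.
\end{proposition}

\subsection{Connection to previous results}

The results of \cite{ER,MMM} place $g(n)/p(n)$ between constant multiples of $n^{-1/2}$ and $n^{-0.003}$. Theorem \ref{wilf} replaces both bounds by an asymptotic equivalence, and Proposition \ref{bounds} puts the exponent between $0.072$ and $0.094$. A discrete form of $\zeta$ already appears in \cite{MMM}, where it describes the longest rows and columns of a random partition. An asymptotic formula requires following all scales, up to the Durfee square, with bounded total error.

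Theorem \ref{macdonald} with $k=2$ shows that two random partitions are comparable with probability asymptotic to $2c_2n^{-\theta_2}$. So the probability in Macdonald's problem is asymptotic to a constant times the square of the probability in Wilf's problem. A Kostka number $K_{\lambda\tilde\lambda}$ is nonzero exactly when $\lambda\succeq\tilde\lambda$. Hence the Kostka matrix for partitions of $n$ has $(c_2+o(1))n^{-\theta_2}p(n)^2$ nonzero entries. By the Gale--Ryser theorem, this is also the number of pairs of partitions of $n$ that are the two degree sequences of a bipartite graph.

\section{Outline}

Let $N$ be of order $\sqrt n$. The formulas are suggested by the following steps.

\begin{itemize}
\item Replace the sets $A(\lambda)$ and $B(\lambda)$ by independent random binary words.
\item Read the words from right to left. After rescaling, the differences of the functions $F_A$ look like differences of copies of $\zeta$, run for time $\log N$.
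\item Conclude from \eqref{theta} that $k$ such functions stay ordered with probability about $N^{-\theta_k}$.
\item Impose the conditions \eqref{pair} by a local limit theorem.
\end{itemize}

The second step is false at both ends of the time interval. At the start the words contain only a few ones, and their positions are Poissonian. At the end the density of ones levels off. Moreover, the event of interest is rare, so a coupling that merely succeeds with high probability is not enough. We therefore compare the words with the Gaussian process on one time block at a time. The relative error on a block is exponentially small in its distance from the two ends. The ends themselves affect only the constants.

Section \ref{notation} defines the random words, and Section \ref{encode} relates them to partitions. Section \ref{statements} states the limit theorems that we need, and Section \ref{main} deduces Theorems \ref{wilf} and \ref{macdonald}. The remaining sections supply the proofs of the limit theorems. Section \ref{gauss} concerns only Gaussian processes, and Section \ref{proofs} carries out the comparison.

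\section{Notation}\label{notation}

Fix $k\ge2$, and write $d=k-1$ and $\theta=\theta_k$. The constants $c,C>0$ may change from line to line. Unless we say otherwise, they depend only on $k$. Inequalities between vectors are coordinatewise, $y_+$ is the coordinatewise positive part, and $\1$ is the all-ones vector.

\subsection{The random words}

Let $N$ be a large real number and put $U=\log N$. Let $\xi^i_m$, for $1\le i\le k$ and $m\ge1$, be independent Bernoulli variables with means
\[
q_m=\frac1{1+e^{m/N}} .
\]
The sets $A^i=\{m:\xi_m^i=1\}$ are almost surely finite. For $x\ge0$, define
\[
\W(x)=\{F_{A^1}\ge F_{A^2}\ge\dots\ge F_{A^k}\text{ on }[x,\infty)\}.
\]
On this event the path $(F_{A^1},\dots,F_{A^k})$, read from $\infty$ down to $x$, stays in the Weyl chamber. The event depends only on the letters $\xi^i_m$ with $m>x$.

For an interval $J\subset(0,\infty)$, let
\[
S_J=\Big(N^{-1/2}\sum_{m\in J}(\xi_m^i-q_m),\ N^{-3/2}\sum_{m\in J}m(\xi_m^i-q_m)\Big)_{1\le i\le k}\in\R^{2k},
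\]
and let $S=S_{(0,\infty)}$. We write points of $\R^{2k}$ as $s=(s_1^i,s_2^i)_{i\le k}$. Put $\Sigma=(\#A^i,\sum_{a\in A^i}a)_{i\le k}$, and let $\sigma\mapsto\hat\sigma$ be the centering and scaling that takes $\Sigma$ to $S$.

\subsection{The processes $Y$ and $\tilde Y$}

For $u\le U$ put $x(u)=N(U-u)$. Define $Y_u=(X_u,Z_u)\in\R^d\times\R^d$ by
\[
X_u^i=e^{-u/2}(D_{A^i}-D_{A^{i+1}})(x(u)),\qquad
Z_u^i=e^{-u/2}N^{-1}(F_{A^i}-F_{A^{i+1}})(x(u)).
\]
Then $\W(x(u))$ is the event that $Z\ge0$ on $(-\infty,u]$. For $u\le v\le U$ we have
\begin{equation}\label{linear}
Y_v=M_{v-u}Y_u+R_{u,v},\qquad M_t(x,z)=e^{-t/2}(x,z+tx),
\end{equation}
where $R_{u,v}$ is centered and depends only on the letters in $(x(v),x(u)]$. We use \eqref{linear} to start the process at time $u$ from any $y\in\R^{2d}$. Since $\sum_{m>x(u)}q_m\le Ce^u$, the inequalities of Rosenthal and Doob give, for each $a\ge2$ and all $0\le u\le U$,
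\begin{equation}\label{moments}
\E|Y_u|^a\le C_a,\qquad \E\sup_{u\le v\le\min(u+4,U)}|R_{u,v}|^a\le C_a .
\end{equation}

Let $\beta^i$ be the Brownian motion that defines $\zeta^i$. The Gaussian counterpart of $Y$ is $\tilde Y=(\tilde X,\tilde Z)$, where
\[
\tilde X_u^i=e^{-u/2}(\beta^i-\beta^{i+1})(e^u),\qquad \tilde Z^i_u=\zeta^i(u)-\zeta^{i+1}(u).
\]
It is a stationary Markov process, and
\begin{equation}\label{ou}
\tilde Y_t=M_t\tilde Y_0+\tilde R_t,\qquad \tilde R_t=\int_0^tM_{t-s}(dW_s,0),
\end{equation}
where $W$ is a Brownian motion in $\R^d$ with invertible covariance matrix. We write $\nu$ for the stationary law, a nondegenerate Gaussian measure.

\subsection{Monotone functions}

Define the killed transition operators
\begin{align*}
Q_{u,v}f(y)&=\E\big[f(Y_v);\,Z\ge0\text{ on }[u,v]\,\big|\,Y_u=y\big],\\
K_tf(y)&=\E\big[f(\tilde Y_t);\,\tilde Z\ge0\text{ on }[0,t]\,\big|\,\tilde Y_0=y\big].
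\end{align*}
Put $\alpha=3(\theta+1)$ and $V(y)=(1+|y_+|)^\alpha$. Let $\M$ be the set of nonnegative functions $f$ on $\R^{2d}$ that are nondecreasing in every coordinate and satisfy
\[
\|f\|:=\sup f/V<\infty .
\]
The matrix $M_t$ has nonnegative entries. It follows that $V(M_ty+w)\le CV(y)(1+|w|)^\alpha$ for $t\le4$, and that $Q_{u,v}$ and $K_t$ map $\M$ into itself for $0\le u\le v\le U$ and $t\ge0$.

\section{From partitions to paths in the Weyl chamber}\label{encode}

We use the following form of the Erd\H{o}s--Gallai criterion; see \cite{SH,RA}. A partition $\lambda$ of an even integer is graphical if and only if
\[
\sum_{i\le j}\lambda_i'\ge\sum_{i\le j}(\lambda_i+1)\qquad\text{for all }1\le j\le r,
\]
where $r$ is the side of its Durfee square.

\begin{lemma}\label{order}
Let $\lambda$ and $\tilde\lambda$ be partitions of $n$.
\begin{enumerate}
\item If $n$ is even, then $\lambda$ is graphical if and only if $F_{B(\lambda)}\ge F_{A(\lambda)}$ on $[0,\infty)$.
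\item We have $\lambda\succeq\tilde\lambda$ if and only if $F_{A(\lambda)}\ge F_{A(\tilde\lambda)}$ and $F_{B(\tilde\lambda)}\ge F_{B(\lambda)}$ on $[0,\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t=(t_i)$ be a decreasing sequence that is finite or tends to $-\infty$. Then
\[
F_t(x):=\sum_i(t_i-x)_+=\max_{j\ge0}\,(t_1+\dots+t_j-jx),
\]
and for $x=t_j$ the maximum is attained at $j$. Let $\tilde t$ be another such sequence with the same index set. If the partial sums of $t$ are at least those of $\tilde t$, then $F_t\ge F_{\tilde t}$ everywhere. Conversely, $F_t(t_j)\ge F_{\tilde t}(t_j)$ implies the inequality between the $j$th partial sums.

The criterion above says that the partial sums of $(b_i)$ are at least those of $(a_i)$. Since $b_j\ge0$, this proves (1).

For (2), use $t_i=\lambda_i-i+1$ for all $i\ge1$. The positive terms of this sequence are $a_1,\dots,a_r$, so $F_t=F_{A(\lambda)}$ on $[0,\infty)$. The other terms are the integers $-b$ with $b\ge0$ and $b\notin\{b_1,\dots,b_r\}$. For $x\ge0$, the identity $(x-b)_+=x-b+(b-x)_+$ gives
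\begin{align*}
F_t(-x)&=\sum_{i\le r}(a_i+x)+\sum_{b\ge0}(x-b)_+-\sum_{i\le r}(x-b_i)_+\\
&=n+\sum_{b\ge0}(x-b)_+-F_{B(\lambda)}(x).
\end{align*}
The first two terms are the same for $\lambda$ and $\tilde\lambda$, and (2) follows.
\end{proof}

The next lemma is the analogue, for Frobenius coordinates, of Fristedt's conditioning device \cite{Fristedt}.

\begin{lemma}\label{boltz}
Let $N=\sqrt{6n}/\pi$, and let $A,B$ be independent copies of $A^1$. Conditioned on \eqref{pair}, the pair $(A,B)$ encodes a uniform partition of $n$. The probability of \eqref{pair} is asymptotic to $1/(2\sqrt3\,n)$. Also $\E\sum_{a\in A}a=n/2+O(N)$.
\end{lemma}

\begin{proof}
Every pair satisfying \eqref{pair} has probability $e^{-n/N}\prod_{m\ge1}(1+e^{-m/N})^{-2}$. By Euler--Maclaurin summation,
\[
\prod_{m\ge1}(1+e^{-m/N})\sim2^{-1/2}e^{\pi^2N/12},\qquad \sum_{m\ge1}mq_m=\frac{\pi^2N^2}{12}+O(N).
\]
Now use $\pi^2N^2/6=n$ and the Hardy--Ramanujan formula, which reads $p(n)\sim e^{2n/N}/(4\sqrt3\,n)$.
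\end{proof}

\section{Random walks in the Weyl chamber}\label{statements}

This section collects the limit theorems for the random words. Their proofs are given in Section \ref{proofs}. All limits are as $N\to\infty$.

The first result handles the letters beyond position $N$. Note that $Y_{U-1}$ is a linear function of $S_{(N,\infty)}$, with coefficients that do not depend on $N$.

\begin{proposition}\label{weak}
The measures
\[
\mu_N=N^\theta\,\P\big(S_{(N,\infty)}\in\cdot\,,\ \W(N)\big)
\]
have bounded total mass and bounded first moment. They converge weakly to a nonzero finite measure $\mu$. For $\mu$-almost every point, the corresponding value of $Z_{U-1}$ has all coordinates strictly positive.
\end{proposition}

The remaining letters are handled by a standard local limit theorem. Let $\chi(s)=e^s/(1+e^s)^2$ and define
\[
\Gamma_{a,b}=\Big(\int_a^b\sqrt{\chi(s)}\,d\beta^i(s),\ \int_a^bs\sqrt{\chi(s)}\,d\beta^i(s)\Big)_{1\le i\le k}.
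\]

\begin{lemma}\label{lclt}
Fix $0\le a<b\le1$, and let $\gamma_{a,b}$ be the density of $\Gamma_{a,b}$.
\begin{enumerate}
\item We have $N^{2k}\P(S_{(aN,bN]}=s)-\gamma_{a,b}(s)\to0$, uniformly over $s$ in the translated lattice that carries $S_{(aN,bN]}$. The same holds for a single word, with $N^2$ in place of $N^{2k}$.
\item If lattice points $s_N$ converge to $s$, then $(S_{(tN,N]})_{0\le t\le1}$ conditioned on $S_{(0,N]}=s_N$ converges in distribution to $(\Gamma_{t,1})_{0\le t\le1}$ conditioned on $\Gamma_{0,1}=s$.
\end{enumerate}
\end{lemma}

Together these give a local limit theorem for words that stay in the chamber. Let
\[
w_N(\sigma)=\P(\W(0),\ \Sigma=\sigma),\qquad \cO=\{s\in\R^{2k}:s_2^1>s_2^2>\dots>s_2^k\}.
\]

\begin{theorem}\label{local}
There is a bounded measurable function $\varphi:\cO\to(0,\infty)$ for which the following hold.
\begin{enumerate}
\item For all $\sigma$ we have $w_N(\sigma)\le CN^{-2k-\theta}$, and $w_N(\sigma)=0$ unless $\hat\sigma$ lies in the closure of $\cO$.
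\item If $\hat\sigma_N\to s\in\cO$, then $N^{2k+\theta}w_N(\sigma_N)\to\varphi(s)$.
\item For all $L>0$ we have $\P(\W(0),\ |S|>L)\le CN^{-\theta}/L$.
\end{enumerate}
\end{theorem}

\section{The asymptotic formulas}\label{main}

Throughout this section $N=\sqrt{6n}/\pi$.

\begin{proof}[Proof of Theorem \ref{wilf}]
Take $k=2$. Let $\mathcal P$ be the event that $(A,B)=(A^2,A^1)$ satisfies \eqref{pair}. By Lemmas \ref{order} and \ref{boltz},
\begin{equation}\label{ratio}
\frac{g(n)}{p(n)}\sim2\sqrt3\,n\,\P(\W(0)\cap\mathcal P).
\end{equation}

We first bound the contribution of large values of $S$. If $|S|>3L$, then one of $S_{(N,\infty)}$, $S_{(N/2,N]}$ and $S_{(0,N/2]}$ has norm greater than $L$. By Proposition \ref{weak} and Markov's inequality, the intersection of each of these three events with $\W(N)$ has probability at most $CN^{-\theta}/L$. Each intersection is independent of the letters in one of the windows $(0,N/2]$ and $(N/2,N]$. Condition on all letters except those of $A^2$ in that window. By Lemma \ref{lclt}(1), the conditional probability of $\mathcal P$ is at most $CN^{-2}$. Hence
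\begin{equation}\label{slice}
\P(\W(0)\cap\mathcal P,\ |S|>3L)\le CN^{-2-\theta}/L .
\end{equation}

The event $\mathcal P$ depends only on $\Sigma$. A value $\sigma$ that it allows is specified by $(\hat\sigma_1^1,\hat\sigma_2^1)$, which ranges over a translated lattice with cells of area $N^{-2}$, and by one of two choices for $\#A^2-\#A^1$. By Lemma \ref{boltz}, such values satisfy
\[
(\hat\sigma_1^2,\hat\sigma_2^2)=(\hat\sigma_1^1,-\hat\sigma_2^1)+O(N^{-1/2}).
\]
Apply Theorem \ref{local} and bounded convergence on bounded sets, and use \eqref{slice} outside them. We obtain
\[
N^{2+\theta}\,\P(\W(0)\cap\mathcal P)\longrightarrow2\int_{\R\times(0,\infty)}\varphi(s_1,s_2,s_1,-s_2)\,ds_1\,ds_2 .
\]
The integral is positive because $\varphi>0$, and it is finite by \eqref{slice} and the boundedness of $\varphi$. Since $n=\pi^2N^2/6$, the theorem follows from \eqref{ratio}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{macdonald}]
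Let $(B^1,\dots,B^k)$ be an independent copy of $(A^1,\dots,A^k)$. Conditioned on all $k$ pairs $(A^i,B^i)$ satisfying \eqref{pair}, these pairs encode independent uniform partitions of $n$. By Lemma \ref{order}, the partitions form a chain exactly when $\W(0)$ holds both for $(A^1,\dots,A^k)$ and for $(B^k,\dots,B^1)$. Therefore
\[
\P(\lambda^1\succeq\dots\succeq\lambda^k)\sim(2\sqrt3\,n)^k\sum_\sigma\sum_{\sigma^*}w_N(\sigma)\,w_N(\sigma^*).
\]
The inner sum is over the $2^k$ values of $\Sigma$ for $(B^k,\dots,B^1)$ that are compatible with $\sigma$ and \eqref{pair}. After centering and scaling, each of them is $\iota(\hat\sigma)+O(N^{-1/2})$, where
\[
\iota(s)=\big(s_1^{k+1-i},-s_2^{k+1-i}\big)_{i\le k}.
\]
The map $\iota$ preserves $\cO$.

The points $\hat\sigma$ form a translated lattice with cells of volume $N^{-2k}$. By parts (1) and (3) of Theorem \ref{local}, the terms with $|\hat\sigma|>L$ add up to at most $CN^{-2k-2\theta}/L$. Bounded convergence for the other terms gives
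\[
N^{2k+2\theta}\sum_\sigma\sum_{\sigma^*}w_N(\sigma)\,w_N(\sigma^*)\longrightarrow2^k\int_\cO\varphi(s)\,\varphi(\iota(s))\,ds\in(0,\infty).
\]
Substituting $n=\pi^2N^2/6$ finishes the proof.
\end{proof}

\section{Gaussian processes in the Weyl chamber}\label{gauss}

We begin with a fact about integrated Gaussian bridges.

\begin{lemma}\label{bridge}
Let $W$ be as in \eqref{ou}, let $\omega$ be a positive continuous function on $[0,T]$, and let
\[
I(t)=z+tx+\int_0^t(t-s)\,\omega(s)\,dW_s .
\]
Suppose that all coordinates of $z$ are positive. Condition on values of $I(T)$ and $I'(T)$, where all coordinates of $I(T)$ are positive. Then with positive probability all coordinates of $I$ stay positive on $[0,T]$, and almost surely no coordinate has minimum exactly $0$. Both conclusions also hold without the conditioning.
\end{lemma}

\begin{proof}
The function $\psi(t)=t^2(T-t)^2\1$ lies in the Cameron--Martin space of the conditioned process. So for each $L\in\R$ the laws of $I$ and $I+L\psi$ have the same null sets. For every path, $I+L\psi$ is positive once $L$ is large, which gives the first claim. For every path and every coordinate, the minimum of that coordinate of $I+L\psi$ equals $0$ for at most one $L$. Fubini's theorem gives the second claim. To remove the conditioning, integrate over the endpoint and note that almost surely no coordinate of $I(T)$ is $0$.
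\end{proof}

Up to a deterministic positive factor, $\tilde Z$ has the form in Lemma \ref{bridge}. So do the Gaussian limits of $Z$ on the intervals $[U-\ell,U]$ for fixed $\ell$.

We will use Jentzsch's theorem in the following form \cite[Theorem V.6.6]{Schaefer}. If a compact integral operator on $L^2$ has an almost everywhere positive kernel, then its spectral radius is positive and is an algebraically simple eigenvalue. The corresponding eigenfunctions of the operator and of its adjoint can be taken almost everywhere positive, and every other eigenvalue has smaller modulus.

Let $H=\R^d\times(0,\infty)^d$.

\begin{proposition}\label{spectral}
The limit \eqref{theta} exists and is finite. There are a number $\gamma\in(0,1]$, a function $h\in\M$ that is positive on $H$, and a probability measure $\rho$ equivalent to Lebesgue measure on $H$, such that $\rho(V)<\infty$ and
\begin{align}
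\big|e^{\theta t}K_tf(y)-\rho(f)h(y)\big|&\le Ce^{-\gamma t}\|f\|(1+|y|)^\alpha,\label{gap}\\
\|K_tf\|&\le Ce^{-\theta t}\|f\|\label{Kbound}
\end{align}
for all $f\in\M$, $t\ge0$ and $y\in\R^{2d}$.
\end{proposition}

\begin{proof}
The operators $K_t$ form a contraction semigroup on $L^2(H,\nu)$. The kernel of $K_1$ with respect to $\nu$ is the product of two factors. One is the density of $(\tilde Y_0,\tilde Y_1)$ with respect to $\nu\otimes\nu$. The other is the probability that the corresponding bridge has $\tilde Z\ge0$. The kernel is therefore positive on $H\times H$, by Lemma \ref{bridge}.

The Gaussian vector $(\tilde Y_0,\tilde Y_1)$ is nondegenerate. The squared $L^2(\nu\otimes\nu)$ norm of the first factor is thus $\prod_i(1-r_i^2)^{-1}<\infty$, where the $r_i<1$ are the canonical correlations. Hence $K_1$ is Hilbert--Schmidt, and Jentzsch's theorem applies.

Write the leading eigenvalue as $e^{-\theta}$, for the moment taking this as the definition of $\theta$. Let $h$ and $h^*$ be the positive eigenfunctions of $K_1$ and its adjoint, normalized so that $\rho=h^*\nu$ is a probability measure and $\rho(h)=1$. Each $K_t$ commutes with $K_1$, so it preserves the span of $h$ and the complementary spectral subspace. On the span of $h$ it acts by a scalar in $[0,1]$ that is multiplicative in $t$, and hence equals $e^{-\theta t}$. By compactness the rest of the spectrum of $K_1$ lies in a smaller disc. Thus for some $\gamma\in(0,1]$,
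\begin{equation}\label{L2}
\big\|e^{\theta t}K_tf-\rho(f)h\big\|_{L^2(H,\nu)}\le Ce^{-\gamma t}\|f\|_{L^2(H,\nu)} .
\end{equation}
Taking $f=1$ and integrating against $\nu$ shows that the limit \eqref{theta} exists and equals $\theta$. Also $\rho(V)<\infty$, because $V$ and $h^*$ are square integrable.

We now pass to pointwise bounds. Define $h$ at every point by $h=e^\theta K_1h$. Given $y$, put $t_0=1+3\log(1+|y|)$. Since $|M_ty|\le Ce^{-t/3}|y|$, the law of $\tilde Y_{t_0}$ started from $y$ is Gaussian with bounded mean. Its covariance lies between that of $\tilde R_1$ and that of $\nu$. Its density with respect to $\nu$ is therefore bounded in $L^2(\nu)$, uniformly in $y$, and so
\[
|K_{t_0}f(y)|\le C\|f\|_{L^2(H,\nu)} .
\]
In particular $h(y)\le Ce^{\theta t_0}$.

For $t\ge t_0$, apply the last display to $e^{\theta(t-t_0)}K_{t-t_0}f-\rho(f)h$ and use \eqref{L2}. This bounds the left side of \eqref{gap} by $Ce^{(\theta+\gamma)t_0}e^{-\gamma t}\|f\|$, which is enough because $3(\theta+\gamma)\le\alpha$. For $t<t_0$, ignore the killing to get
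\[
e^{(\theta+\gamma)t}K_tf(y)\le C\|f\|e^{\alpha t/3}(1+e^{-t/3}|y|)^\alpha\le C\|f\|(1+|y|)^\alpha .
\]
The term $e^{\gamma t}\rho(f)h(y)$ obeys the same bound. This proves \eqref{gap}.

By \eqref{gap}, $h$ is the pointwise limit of the monotone functions $e^{\theta t}K_t1$. So it is monotone, and therefore positive everywhere on $H$. Finally, $h\in\M$ and \eqref{Kbound} follow from the bounds above, since $h(y)\le h(y_+)$ and $K_tf(y)\le K_tf(y_+)$.
\end{proof}

\section{Proofs of the results on random walks}\label{proofs}

\subsection{Comparison on one block}

For $0\le u\le U$, write
\[
\varepsilon_u=e^{-cu}+e^{-c(U-u)},
\]
where $c>0$ is a small constant that may be decreased finitely many times.

\begin{lemma}\label{couple}
If $0\le u<v\le\min(u+2,U)$, then $(R_{u,u+t})_{t\le v-u}$ and $(\tilde R_t)_{t\le v-u}$ can be coupled so that their uniform distance exceeds $C\varepsilon_u$ with probability at most $C\varepsilon_u$.
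\end{lemma}

\begin{proof}
Use Skorokhod's embedding to realize the variables $\xi^i_m-q_m$, for $m\in(x(v),x(u)]$ in decreasing order, as successive increments of a Brownian motion $\beta^i$. The durations $T_m^i$ are independent, with $\E T^i_m=q_m(1-q_m)$ and $\E(T_m^i)^2\le Cq_m$. Let $\tau^i_t$ be the sum of the $T_m^i$ over $x(u+t)<m\le x(u)$. Since $q_m(1-q_m)=e^{-m/N}+O(e^{-2m/N})$,
\[
\E\tau^i_t=e^{u+t}-e^u+O(1+e^{2u-U}),\qquad \operatorname{Var}\tau^i_t\le Ce^u .
\]
By Kolmogorov's inequality, outside an event of probability $Ce^{-u/2}$,
\[
\sup_t e^{-u}\big|\tau^i_t-(e^{u+t}-e^u)\big|\le C(e^{-u/4}+e^{u-U}).
\]
Brownian scaling and the Brownian modulus of continuity now give
\[
\sup_te^{-u/2}\big|\beta^i(\tau_t^i)-\beta^i(e^{u+t}-e^u)\big|\le C\varepsilon_u
\]
outside an event of probability $C\varepsilon_u$.

The centerings $q_m$ cancel in the differences between consecutive words. The first $d$ coordinates of $e^{(u+t)/2}R_{u,u+t}$ are therefore the consecutive differences of the $\beta^i(\tau^i_t)$, and the last $d$ are their integrals in $t$. The same construction with $\beta^i(e^{u+t}-e^u)$ gives a copy of $e^{(u+t)/2}\tilde R_t$.
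\end{proof}

The next lemma replaces the words by Gaussian noise on one block. The preceding block supplies the smoothing needed to deal with the killing.

\begin{lemma}\label{swap}
Let $0\le u_0<u_1<u_2\le U$, with both gaps in $[1,2]$. For $f\in\M$,
\[
\big|Q_{u_0,u_1}(Q_{u_1,u_2}-K_{u_2-u_1})f\big|\le C\varepsilon_{u_0}\|f\|\,V .
\]
\end{lemma}

\begin{proof}
Assume $\|f\|\le1$. Use the coupling of Lemma \ref{couple} independently on the two blocks, and start three processes from $y$ at time $u_0$. The process $Y$ is driven by the words on both blocks, and $\tilde Y$ by the Gaussian noise on both. The process $Y'$ is driven by the words on the first block and by the Gaussian noise on the second. Put $\delta=C\varepsilon_{u_0}$. Outside an event of probability at most $\delta$, both $Y$ and $Y'$ stay within $\delta$ of $\tilde Y$.

For a path $\eta$ on $[u_1,u_2]$, let $\Phi(\eta)=f(\eta(u_2))$ if the last $d$ coordinates of $\eta$ stay nonnegative, and $\Phi(\eta)=0$ otherwise. The functional $\Phi$ is nondecreasing. Since $Y$ and $Y'$ agree on the first block, the quantity to be bounded is at most $\E|\Phi(Y)-\Phi(Y')|$. By \eqref{moments} and the Cauchy--Schwarz inequality, the exceptional event contributes at most $C\delta^{1/2}V(y)$. Off that event,
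\begin{equation}\label{sandwich}
|\Phi(Y)-\Phi(Y')|\le\Phi(\tilde Y+\delta\1)-\Phi(\tilde Y-\delta\1).
\end{equation}

Let $W$ be the Brownian motion driving $\tilde Y$ from time $u_0$. Its covariance matrix is invertible, so some linear function $G$ of $W_1$ is standard normal and has the same covariance $c_0>0$ with every coordinate of $W_1$. On $[u_1,u_2]$ we can write $\tilde Y=\eta+G\psi$, where $\eta$ is independent of $G$ and, by \eqref{ou},
\[
\psi(u_0+t)=c_0\int_0^1M_{t-s}(\1,0)\,ds\ge c\1\qquad(1\le t\le4).
\]
The right side of \eqref{sandwich} is thus at most
\[
\Phi\big(\eta+(G+C\delta)\psi\big)-\Phi\big(\eta+(G-C\delta)\psi\big).
\]
We have $\E\,\Phi(\eta+a\psi)\le CV(y)(1+|a|)^\alpha$ for $a\in\R$. If $\phi$ is the standard normal density, the expectation of the last display is therefore at most
\[
CV(y)\int_\R|\phi(a-C\delta)-\phi(a+C\delta)|\,(1+|a|)^\alpha\,da\le C\delta\,V(y).
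\]
The total error is at most $C\delta^{1/2}V(y)$. Halving the constant $c$ in $\varepsilon_u$ gives the lemma.
\end{proof}

\subsection{Summing over scales}

\begin{lemma}\label{sum}
For $0\le u\le v\le U$,
\begin{equation}\label{Qbound}
Q_{u,v}V\le Ce^{-\theta(v-u)}V .
\end{equation}
If also $v\ge u+2$, then for $f\in\M$,
\begin{equation}\label{Qapprox}
\big|Q_{u,v}f-Q_{u,u+1}K_{v-u-1}f\big|\le C\big(e^{-cu}+e^{-c(U-v)}\big)e^{-\theta(v-u)}\|f\|\,V .
\end{equation}
\end{lemma}

\begin{proof}
For $v<u+2$, the bound \eqref{Qbound} follows from \eqref{moments}. Otherwise choose $u=u_0<u_1<\dots<u_l=v$ with $u_1=u+1$ and all gaps in $[1,2]$. For $1\le j\le l$, telescoping gives
\begin{multline*}
Q_{u_0,u_j}f-Q_{u_0,u_1}K_{u_j-u_1}f\\
=\sum_{i=1}^{j-1}Q_{u_0,u_{i-1}}\,Q_{u_{i-1},u_i}\big(Q_{u_i,u_{i+1}}-K_{u_{i+1}-u_i}\big)K_{u_j-u_{i+1}}f .
\end{multline*}
Put $m_j=e^{\theta(u_j-u_0)}\|Q_{u_0,u_j}V\|$. By Lemma \ref{swap} and \eqref{Kbound}, the $i$th term has absolute value at most
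\[
C\,\varepsilon_{u_{i-1}}\,m_{i-1}\,e^{-\theta(u_j-u_0)}\|f\|\,V .
\]
Taking $f=V$, and using \eqref{Kbound} once more for the term $Q_{u_0,u_1}K_{u_j-u_1}V$, we get
\[
m_j\le C+C\sum_{i=1}^{j-1}\varepsilon_{u_{i-1}}m_{i-1}.
\]
Moreover $\sum_i\varepsilon_{u_i}\le C(e^{-cu}+e^{-c(U-v)})\le C$. The discrete Gronwall inequality shows that $m_j\le C$, which is \eqref{Qbound}. Inserting this bound in the telescoping sum gives \eqref{Qapprox}.
\end{proof}

For $f\in\M$ and $0\le v\le U$, define
\[
\Lambda_N(f,v)=e^{\theta v}\,\E\big[f(Y_v);\,\W(x(v))\big].
\]
By \eqref{Qbound} with $u=0$ and by \eqref{moments},
\begin{equation}\label{alive}
\Lambda_N(1,v)\le\Lambda_N(V,v)\le C .
\end{equation}

\begin{proposition}\label{yaglom}
There is $\kappa\in(0,\infty)$ such that for every $\ell\ge1$,
\[
\limsup_{N\to\infty}\ \sup_{f\in\M,\ \|f\|\le1}\big|\Lambda_N(f,U-\ell)-\kappa\rho(f)\big|\le Ce^{-c\ell}.
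\]
\end{proposition}

\begin{proof}
We first show that $\Lambda_N(1,v)$ converges for each fixed $v$. On $(-\infty,v]$, the point sets $\{U-m/N:m\in A^i\}$ converge to independent Poisson processes with the finite intensity measure $e^u\,du$. The function $e^{u/2}Z_u^i$ is a signed sum of terms $(u-u')_+$, over the points $u'$ of the $i$th and $(i+1)$st sets. It vanishes up to the first of these points and is piecewise linear afterwards. Its values at the later points and at $v$ are nonconstant affine functions of the points, so in the Poisson limit they are almost surely nonzero. Hence $\W(x(v))$ corresponds to a continuity set, and $\Lambda_N(1,v)$ has a limit $\Lambda(v)$.

Let $f\in\M$ with $\|f\|\le1$, and let $0\le u\le v-2\le U-2$. Combining \eqref{Qapprox}, \eqref{alive}, \eqref{gap} and \eqref{moments} gives
\[
\big|\Lambda_N(f,v)-\rho(f)\Lambda_N(h,u+1)\big|\le C\big(e^{-cu}+e^{-c(U-v)}+e^{\theta u-\gamma(v-u)}\big).
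\]
The last term is at most $e^{-u}$ when $v\ge v_u:=u+2+(\theta+1)u/\gamma$. Apply this estimate twice, first with $(f,v)=(1,v_u)$ and then with a general $f$ and $v=U-\ell$. We find
\begin{equation}\label{cauchy}
\limsup_{N\to\infty}\ \sup_{f\in\M,\ \|f\|\le1}\big|\Lambda_N(f,U-\ell)-\rho(f)\Lambda(v_u)\big|\le C(e^{-cu}+e^{-c\ell}).
\end{equation}
Taking $f=1$ and $\ell$ large shows that $\Lambda(v_u)$ is Cauchy as $u\to\infty$. Let $\kappa$ be its limit. Letting $u\to\infty$ in \eqref{cauchy} gives the stated estimate.

It remains to prove that $\kappa>0$. By \eqref{linear} and \eqref{moments}, there is a constant $L$ with the following property. Started from $y_0=L\1$ at any time $u\in[0,U-1]$, the process satisfies $Y\ge\1$ throughout $[u,u+1]$ with probability at least $1/2$. So $Q_{u,u+1}h(y_0)\ge h(\1)/2>0$. By \eqref{Qapprox} and \eqref{gap},
\[
e^{\theta(v-u)}Q_{u,v}1(y_0)\ge\tfrac12h(\1)-C\big(e^{-cu}+e^{-c(U-v)}+e^{-\gamma(v-u)}\big).
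\]
Fix $u$ large. For all large $\ell$, and then all large $N$, the right side at $v=U-\ell$ is at least $h(\1)/4$.

Now fix an integer $L'\ge Le^{u/2}$. Consider the event that, for each $i$, the $i$th point set has exactly $(k-i)L'$ points in $(-\infty,u]$, all of them in $(u-k+i-2,\,u-k+i-1)$. Its probability tends to a positive limit. On this event $X\ge0$ up to time $u$, so $\W(x(u))$ holds, and $Y_u\ge y_0$. Since $Q_{u,v}1$ is monotone, $\liminf_N\Lambda_N(1,U-\ell)$ is bounded below by a positive constant that does not depend on $\ell$. Hence $\kappa>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weak}]
The total mass of $\mu_N$ is bounded by \eqref{alive}. We claim that for integers $1\le\ell\le U$,
\begin{equation}\label{tail}
N^\theta\,\E\big[|S_{(\ell N,\infty)}|^\alpha;\,\W(N)\big]\le Ce^{-c\ell}.
\end{equation}
Split $(\ell N,\infty)$ into the blocks $J_j=(jN,(j+1)N]$ for $\ell\le j<\lfloor U\rfloor$ and a last block $J_{\lfloor U\rfloor}=(\lfloor U\rfloor N,\infty)$. Since $e^j\le N$, Rosenthal's inequality gives
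\[
\E|S_{J_j}|^\alpha\le Cj^\alpha\big(e^{-\alpha j/2}+N^{1-\alpha/2}e^{-j}\big)\le Cj^\alpha e^{-\alpha j/2}.
\]
For $j<\lfloor U\rfloor$, the event $\W(N)$ is contained in $\W((j+1)N)$. The latter is independent of $S_{J_j}$ and has probability at most $CN^{-\theta}e^{\theta j}$, by \eqref{alive}. For the last block we use $1\le CN^{-\theta}e^{\theta j}$. By Minkowski's inequality, the $\alpha$th root of the left side of \eqref{tail} is at most $C\sum_{j\ge\ell}j\,e^{(\theta/\alpha-1/2)j}$. Since $\theta/\alpha<1/3$, this proves \eqref{tail}. The case $\ell=1$ shows that the measures $\mu_N$ have bounded first moments and are tight.

Let $\bar S_J\in\R^2$ be the sum over $i$ of the $k$ pairs that make up $S_J$. The map $S_{(N,\infty)}\mapsto(Y_{U-1},\bar S_{(N,\infty)})$ is a linear isomorphism that does not depend on $N$. By tightness, it is enough to prove the convergence of
\[
I_N=N^\theta\,\E\big[f(Y_{U-1})\,\psi(\bar S_{(N,\infty)});\,\W(N)\big]
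\]
for bounded continuous $f\in\M$ and bounded Lipschitz $\psi\ge0$, because such products determine finite measures. For the next step, constants may depend on $f$ and $\psi$.

Fix an integer $\ell\ge2$ and put
\[
f_{N,\ell}(y)=\E\big[f(Y_{U-1})\,\psi(\bar S_{(N,\ell N]});\,Z\ge0\text{ on }[U-\ell,U-1]\,\big|\,Y_{U-\ell}=y\big].
\]
This function lies in $\M$, and $\|f_{N,\ell}\|\le Ce^{-\theta\ell}$ by \eqref{Qbound}. By \eqref{tail} and H\"older's inequality, and then by Proposition \ref{yaglom},
\begin{align*}
I_N&=e^{\theta\ell}\Lambda_N(f_{N,\ell},U-\ell)+O(e^{-c\ell})\\
&=\kappa e^{\theta\ell}\rho(f_{N,\ell})+O(e^{-c\ell})+o(1)
\end{align*}
as $N\to\infty$. The functional central limit theorem for the letters in $(N,\ell N]$, together with Lemma \ref{bridge}, shows that $f_{N,\ell}(y)$ converges for every $y\in H$. Hence $\rho(f_{N,\ell})$ converges, and
\[
\limsup_NI_N-\liminf_NI_N\le Ce^{-c\ell}.
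\]
Letting $\ell\to\infty$ proves that $\mu_N$ converges weakly to some finite measure $\mu$.

To see that $\mu\ne0$, apply Proposition \ref{yaglom} to the indicator of $\{y\ge\1\}$, which has positive $\rho$-measure. For a large fixed $\ell$ and all large $N$, we get
\[
\P\big(\W(\ell N),\ Y_{U-\ell}\ge\1\big)\ge c_\ell N^{-\theta}
\]
with $c_\ell>0$. Also $Q_{U-\ell,U-1}1(\1)$ has a positive limit, by the functional central limit theorem and Lemma \ref{bridge}. Monotonicity now shows that the mass of $\mu_N$ is bounded below.

Finally, condition on the letters beyond $2N$ and apply the central limit theorem to $R_{U-2,U-1}$. With \eqref{alive}, this gives
\[
\limsup_NN^\theta\,\P\big(\W(N),\ Z^i_{U-1}<\delta\big)\le C\delta
\]
for all $i$ and all $\delta>0$. This proves the last assertion.
\end{proof}

\subsection{The local limit theorems}

\begin{proof}[Proof of Lemma \ref{lclt}]
In this proof, constants may depend on $a$ and $b$. The words are independent, so for (1) it suffices to treat one of them. Let $J$ be the set of integers in $(aN,bN]$, and write $\langle t\rangle$ for the distance from $t$ to $2\pi\Z$. The means $q_m$ are bounded away from $0$ and $1$ on $J$. So the characteristic function of $(\sum_J\xi_m,\sum_Jm\xi_m)$ at $(t_1,t_2)\in[-\pi,\pi]^2$ has modulus at most
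\[
\exp\Big(-c\sum_{m\in J}\langle t_1+mt_2\rangle^2\Big).
\]
If $|t_2|\le1/N$, then $|t_1+mt_2|\le\pi+1$ on $J$, and the sum is at least $c(Nt_1^2+N^3t_2^2)$. If $|t_2|>1/N$, then the integer $l=\min(\lfloor\#J/2\rfloor,\lfloor\pi/|t_2|\rfloor)$ satisfies $\langle lt_2\rangle\ge c$. Comparing the terms $m$ and $m+l$ shows that the sum is at least $cN$. Fourier inversion, the central limit theorem and dominated convergence now give (1).

For (2), fix $\epsilon\in(0,1)$. The conditioned law of the letters in $(\epsilon N,N]$ has a density with respect to their unconditioned law. On the event $S_{(\epsilon N,N]}=s'$, this density is
\[
\frac{\P(S_{(0,\epsilon N]}=s_N-s')}{\P(S_{(0,N]}=s_N)} .
\]
By (1), it is bounded and converges uniformly to $\gamma_{0,\epsilon}(s-s')/\gamma_{0,1}(s)$. The functional central limit theorem then gives the claimed convergence on $[\epsilon,1]$. In the same way, the conditioned law of the letters in $(0,N/2]$ has a bounded density. This gives tightness on $[0,1/2]$ and completes the proof.
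\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
The value $F_{A^i}(0)$ is the sum of the elements of $A^i$. So $w_N(\sigma)=0$ unless $\hat\sigma$ is in the closure of $\cO$. Conditioning on the letters beyond $N$ gives
\[
N^{2k+\theta}w_N(\sigma)=\int\Psi_N(\sigma,s')\,\mu_N(ds'),
\]
where
\[
\Psi_N(\sigma,s')=N^{2k}\,\P\big(S_{(0,N]}=\hat\sigma-s',\ Z\ge0\text{ on }[U-1,U]\,\big|\,S_{(N,\infty)}=s'\big).
\]
By Lemma \ref{lclt}(1) we have $\Psi_N\le C$, which proves (1).

Suppose that $\hat\sigma_N\to s\in\cO$. Suppose also that possible values $s'_N$ of $S_{(N,\infty)}$ converge to a point $s'$ at which all coordinates of $Z_{U-1}$ are positive. The path of $Z$ on $[U-1,U]$ is a continuous function of $s'_N$ and $(S_{(tN,N]})_{0\le t\le1}$. Under the conditioning $S_{(0,N]}=\hat\sigma_N-s_N'$, its endpoint $Z_U$ converges to the vector $(s_2^i-s_2^{i+1})_{i\le d}$, which has positive coordinates.

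In the Gaussian limit of Lemma \ref{lclt}(2), the sum of the $k$ Brownian motions is independent of their differences. So the limit of $Z$ is, up to a deterministic positive factor, a bridge of the kind in Lemma \ref{bridge}. Let $b(s,s')>0$ be the probability that this bridge stays positive. Lemmas \ref{lclt} and \ref{bridge} give
\[
\Psi_N(\sigma_N,s'_N)\longrightarrow\gamma_{0,1}(s-s')\,b(s,s')>0 .
\]
By Proposition \ref{weak}, this applies to $\mu$-almost every $s'$. The extended continuous mapping theorem now gives (2), with
\[
\varphi(s)=\int\gamma_{0,1}(s-s')\,b(s,s')\,\mu(ds').
\]
This function is bounded, and it is positive because $\mu\ne0$.

For (3), note that $\W(0)\subset\W(N)$ and $S=S_{(N,\infty)}+S_{(0,N]}$. The second summand is independent of $\W(N)$ and has bounded variance. Proposition \ref{weak} therefore gives $\E[|S|;\W(N)]\le CN^{-\theta}$, and Markov's inequality finishes the proof.
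\end{proof}

\section{Appendix: Bounds on the exponent}

For a continuous centered stationary Gaussian process with nonnegative correlation function $r$, let $\theta(r)$ be the exponential decay rate of the probability that it stays nonnegative on $[0,t]$. Slepian's inequality \cite{Slepian} shows that $r\ge\tilde r$ implies $\theta(r)\le\theta(\tilde r)$. Replacing $r(u)$ by $r(au)$ multiplies the exponent by $a$.

We use two known exponents, neither of which is needed for Theorems \ref{wilf} and \ref{macdonald}. The stationary form of integrated Brownian motion has
\[
r_1(u)=\tfrac32e^{-|u|/2}-\tfrac12e^{-3|u|/2},\qquad\theta(r_1)=\tfrac14;
\]
see \cite{Sinai} and the survey \cite{AS}. The process that governs the real zeros of Kac polynomials has
\[
r_2(u)=\operatorname{sech}(u/2),\qquad\theta(r_2)=\tfrac3{16}.
\]
This value was found by Poplavskyi and Schehr \cite{PS} and proved by FitzGerald, Tribe and Zaboronski \cite{FTZ}.

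\begin{proof}[Proof of Proposition \ref{bounds}]
Put $s=|u|/2$. The correlation function of $\zeta$ is $(1+s)e^{-s}$, and
\[
(1+s)e^{-s}\ge(1+\tanh s)e^{-s}=\operatorname{sech}s .
\]
Hence $\theta_2\le3/16$. For the lower bound, let
\[
\Delta(s)=\tfrac32e^{-s/\sqrt3}-\tfrac12e^{-\sqrt3s}-(1+s)e^{-s}.
\]
Then $\Delta(0)=\Delta'(0)=0$ and
\[
\Delta''+\tfrac4{\sqrt3}\Delta'+\Delta=\Big(\tfrac4{\sqrt3}-2\Big)se^{-s}\ge0 .
\]
The fundamental solution of this equation is a positive multiple of $e^{-s/\sqrt3}-e^{-\sqrt3s}$, which is nonnegative for $s\ge0$. So $\Delta\ge0$. This says that the correlation function of $\zeta$ is at most $r_1(u/\sqrt3)$, and therefore $\theta_2\ge1/(4\sqrt3)$.
\end{proof}

\end{document}
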